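\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Serre's uniformity problem over $\Kab$]{Serre's uniformity problem over the maximal abelian extension of a function field}
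\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve of genus $h$ over a field of characteristic $0$. We study the division fields of non-isotrivial elliptic curves defined over the maximal abelian extension $\Kab$, and not necessarily over $K$. We prove that the image of $\Gal(\overline K/\Kab)$ in $\SL_2(\widehat\Z)$ has index bounded in terms of $h$ alone. In particular, the degrees of cyclic isogenies and the levels of abelian division fields over $\Kab$ are uniformly bounded. More generally, we prove that only finitely many congruence modular and Shimura curves are dominated by an abelian branched cover of a curve of genus $h$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$, let $K$ be the function field of a smooth, projective, geometrically connected curve of genus $h$ over $k$, and let $\Kab$ be its maximal abelian extension. Let $E/\Kab$ be an elliptic curve that is non-isotrivial, meaning that $j(E)$ is transcendental over $k$. Since $\Kab$ contains all roots of unity, the torsion of $E$ gives a representation
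$$\rho_E\colon \Gal(\overline K/\Kab)\longrightarrow \SL_2(\widehat\Z),$$
whose reduction $\rho_{E,n}$ modulo $n$ cuts out the division field $\Kab(E[n])$. We ask how small these fields can be. The curve $E$ may require an abelian extension of $K$ of any degree, with any number of branch points, so small division fields are more common over $\Kab$ than over $K$. When $K=\CC(t)$ and $n\geq3$, the equality $\Kab(E[n])=\Kab$ holds for some $E$ exactly when the modular curve $X(n)$ is dominated by an abelian cover of $\PP^1$. This happens, for example, in the following cases:
\begin{itemize}
\item ($n=3,4,5,6$) $X(n)$ has genus at most $1$;
\item ($n=7$) $X(7)$ is the Klein curve $y^7=t(t-1)^2$;
\item ($n=8,16$) $X(n)$ is an abelian cover of $X(4)\cong\PP^1$;
\item ($n=9$) $X(9)$ is a $(\Z/3\Z)^3$-cover of $X(3)\cong\PP^1$;
\item ($n=25$) $X(25)$, of genus $476$, is a $(\Z/5\Z)^3$-cover of $X(5)\cong\PP^1$.
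\end{itemize}

Earlier work keeps the degree of the field of definition bounded. For $E/\Q$, Gonz\'alez-Jim\'enez and Lozano-Robledo \cite{GL} proved that $\Q(E[n])\subset\Qab$ forces $n\leq 6$ or $n=8$, and Chou \cite{chou} classified the groups $E(\Qab)_{\mathrm{tors}}$. Allen and Genao \cite{AG} and Kim \cite{kim} studied abelian division fields over a fixed number field. Serre's uniformity problem \cite{serre} asks whether the mod $p$ representations of all non-CM curves over a given number field are surjective for all $p$ beyond a common bound. Turcas \cite{turcas} has deduced a positive answer from the Bombieri--Lang conjecture, and reports that Alp\"oge has announced an unconditional one; both bounds depend on the degree of the field. Over function fields, Cojocaru and Hall \cite{CH} gave a bound in terms of the genus, and Abramovich's theorem \cite{abr} gives one in terms of the gonality; see Looper and Yap \cite{LY} for torsion in higher dimension. These results give no uniform bound over an infinite extension.

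Our main result solves Serre's problem over $\Kab$, in its adelic form.

\begin{thm}\label{thm-main}
For every $h\geq 0$ there is a constant $c(h)$ with the following property. If $K$ is a function field of genus $h$ in characteristic $0$, and $E/\Kab$ is a non-isotrivial elliptic curve, then the image of $\rho_E$ has index at most $c(h)$ in $\SL_2(\widehat\Z)$.
\end{thm}

Every finite extension of $\Kab$ lies in the maximal abelian extension of some finite extension of $K$, so a uniform bound holds over each such field as well. We also obtain the following statements.

\begin{cor}\label{cor-main}
There is a constant $n_0(h)$ such that, for $K$ and $E$ as in Theorem \ref{thm-main}:
\begin{enumerate}
\item the image of $\rho_{E,p}$ is $\SL_2(\Z/p\Z)$ for every prime $p>n_0(h)$;
\item $E$ has no cyclic isogeny over $\Kab$ of degree $n>n_0(h)$;
\item the extension $\Kab(E[n])/\Kab$ is non-abelian for every $n>n_0(h)$.
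\end{enumerate}
\end{cor}

Here ``abelian'' cannot be weakened to ``nilpotent'' in the definition of the base field: all the $2$-power torsion of the Legendre curve is rational over a pro-$2$ extension of $\CC(t)$.

Theorem \ref{thm-main} comes from a statement about arbitrary lattices $\Gamma\subset\PSL_2(\R)$. Let $X_\Gamma$ be the compact Riemann surface obtained by adding the cusps to $\Gamma\backslash\HH$. The \emph{Margulis number} $\mu(\Gamma)$ is the supremum of those $r$ such that, for every $z\in\HH$, the elements of $\Gamma$ moving $z$ by at most $r$ generate an elementary group. Abelian covers are always finite, and may be branched.

\begin{thm}\label{thm-geom}
For every $h\geq 0$ there is a constant $\mu_0(h)$ such that, if $\mu(\Gamma)>\mu_0(h)$, then no abelian cover of a compact Riemann surface of genus $h$ has a non-constant holomorphic map to $X_\Gamma$. The inequality $\mu(\Gamma)>\mu_0(h)$ holds for all but finitely many conjugacy classes of congruence lattices.
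\end{thm}

The congruence lattices include those of all Shimura curves, over all totally real fields, and their Atkin--Lehner quotients. It is essential that the hypothesis allows elliptic points and short closed geodesics, since these occur on $X_0(p)$ and $X_{\mathrm{ns}}^+(p)$ for arbitrarily large $p$.

We have not computed the constants, and we do not prove the analogue of Theorem \ref{thm-main} over $\Qab$. That analogue would fail if $\Qab$ were an ample field, which is a well-known open question \cite{BF}. Our only consequence for number fields is conditional.

The article is organized as follows. Section \ref{sec-prior} collects the results that we quote. In Section \ref{sec-prelim} we prove a Schwarz lemma on abelian covers of a disc, whose constants do not depend on the cover. In Section \ref{sec-planar} we build a planar cover of $X_\Gamma$ to which the short geodesics lift, and which has enough bounded holomorphic functions. Section \ref{sec-proof} combines the two to prove the theorems above. In Section \ref{sec-points} we give the conditional application to abelian number fields.

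\section{Prior literature}\label{sec-prior}

We write $\D$ for the unit disc and $\Pi$ for the right half-plane. Hyperbolic metrics have curvature $-1$. The hyperbolic distance on a disc $D$ is $d_D$, and that on $\Pi$ is simply $d$. The letter $A$ denotes an absolute positive constant, which may change from line to line. We begin with two classical theorems.

\begin{thm}[Ahlfors, \cite{ahlfors}]\label{thm-ahlfors}
Let $Y$ be a compact Riemann surface with a conformal metric $\omega$ that is locally the maximum of finitely many smooth metrics of curvature at most $-1$. Then $Y$ has genus at least $2$, and $\omega$ is at most the hyperbolic metric of $Y$.
\end{thm}

\begin{thm}[Koebe; see \cite{AS}, Chapter III]\label{thm-koebe}
A Riemann surface all of whose compact subsurfaces have genus $0$ is isomorphic to a domain in $\PP^1(\CC)$.
\end{thm}

An elementary discrete subgroup of $\PSL_2(\R)$ is cyclic or infinite dihedral. In the second case it consists of translations along one axis and of involutions centered on that axis.

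Let $F$ be a totally real field, and let $\mathcal B\subset M_2(\R)$ be a quaternion algebra over $F$ that is ramified at all real places but one. A lattice is \emph{arithmetic} if it is commensurable with the image of the norm one group of an order in such a $\mathcal B$. It is a \emph{congruence lattice} if it also contains the image of a principal congruence subgroup.

\begin{thm}[Fr\k{a}czyk, Hurtado, Raimbault, \cite{FHR}, Theorem 3.1]\label{thm-fhr}
There is an absolute $\varepsilon_0>0$ such that $\mu(\Gamma)\geq\varepsilon_0[F:\Q]$ for every arithmetic lattice $\Gamma\subset\PSL_2(\R)$.
\end{thm}

\begin{thm}[see \cite{MR}, Chapters 3 and 8; Weisfeiler, \cite{weis}]\label{thm-sa}
Let $\Gamma$ be an arithmetic lattice attached to $F$ and $\mathcal B$.
\begin{enumerate}
\item For $\gamma\in\Gamma$, the number $\operatorname{tr}(\gamma)^2$ is an integer of $F$, and its images at the ramified real places lie in $[0,4]$.
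\item Let $\Lambda\subset\Gamma$ be finitely generated and non-elementary, and let $\Lambda'\subset\SL_2(\R)$ be the preimage of the group generated by the squares in $\Lambda$. Then $\Lambda'$ lies in the norm one group $\mathcal B^1$ and spans $\mathcal B$ over $\Q$. Its closure in the congruence topology of $\mathcal B^1$ contains a principal congruence subgroup.
\end{enumerate}
\end{thm}

For (2), note that the squared traces of $\Lambda'$ generate $F$, because they are unbounded at exactly one real place. Hence $\Lambda'$ is Zariski dense in $\operatorname{Res}_{F/\Q}\mathcal B^1$, and strong approximation applies.

\section{Preliminary results}\label{sec-prelim}

Bounded holomorphic functions on abelian covers are constrained by the Liouville theorems of Lyons and Sullivan \cite{LS} and of Lin (see \cite{LZ}). We need a local estimate that is uniform in the number and position of the branch points. The measures in our first lemma are a form of the Aleksandrov--Clark disintegration for $\zeta\mapsto\zeta^N$ (see \cite{CMR}).

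Fix $N\geq 2$. A holomorphic function on $\D$ can be written uniquely as $\varphi(\zeta)=\sum_{\alpha=0}^{N-1}\varphi_\alpha(\zeta^N)\zeta^\alpha$.

\begin{defn}
A \emph{state over} $w\in\D$ is a functional $\ell(\varphi)=\sum_\alpha\varphi_\alpha(w)u_\alpha$, with $u_0=1$, such that $\re\ell(\varphi)\geq0$ for every holomorphic $\varphi\colon\D\to\Pi$. We call the $u_\alpha=\ell(\zeta^\alpha)$ its \emph{moments}.
\end{defn}

For example, evaluation $\ev_a$ at $a\in\D$ is a state over $a^N$.

\begin{lemma}\label{lem-transport}
Let $\ell$ be a state over $w_0$, with moments $u_\alpha$. Put $u_N=w_0$ and
$$m_\alpha(w)=\frac{u_\alpha(1-\overline{w_0}w)+\overline{u_{N-\alpha}}\,(w-w_0)}{1-|w_0|^2}\qquad(0\leq\alpha<N).$$
If $|w|=1$, the $m_\alpha(w)$ are the moments of a probability measure on $\{\xi:\xi^N=w\}$. If $|w|<1$, they are the moments of a state $\ell^w$ over $w$, and $\ell^{w_0}=\ell$.
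\end{lemma}

\begin{proof}
Let $c_n=\ell(\zeta^n)$, so that $c_{\alpha+Ni}=u_\alpha w_0^i$. For $|\xi|=1$, put
$$\psi(\xi)=\re\ell\Big(\frac{\xi+\zeta}{\xi-\zeta}\Big)=1+\sum_{n\geq1}(c_n\xi^{-n}+\overline{c_n}\xi^n)\geq0.$$
Summing two geometric series gives, for $|w|=1$,
$$\frac1N\sum_{\xi^N=w}\xi^\alpha\psi(\xi)=\frac{u_\alpha}{1-w_0/w}+\frac{\overline{u_{N-\alpha}}\,w}{1-\overline{w_0}w}=\frac{1-|w_0|^2}{|1-\overline{w_0}w|^2}\,m_\alpha(w).$$
Since $m_0=1$, this proves the first assertion. If $\varphi$ is holomorphic near $\overline\D$ and has positive real part, then $w\mapsto\sum\varphi_\alpha(w)m_\alpha(w)$ is holomorphic and has positive real part on the unit circle, hence inside it. A general $\varphi$ is the limit of its dilates $\varphi(r\zeta)$. Finally, $m_\alpha(w_0)=u_\alpha$.
\end{proof}

For the rest of this section, we multiply the metric of $\HH$ by an arbitrary constant $\geq1$, so that its curvature lies in $[-1,0)$. We write $|t-t'|$ for the resulting distance. Let $S\subset\HH$ be closed and discrete, and let $D$ be a ball with no point of $S$ on its boundary. In what follows $s$ runs over the finite set $S\cap D$. Choose isomorphisms $b_s\colon D\to\D$ with $b_s(s)=0$, and put
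$$M_D=\{(t,(\zeta_s)_s)\in D\times\D^{S\cap D}:\ \zeta_s^N=b_s(t)\text{ for all } s\}.$$
This is the maximal abelian cover of $D$ of exponent $N$ that is unramified outside $S$. It extends over a slightly larger ball. We fix a function $f$ with values in $\Pi$, holomorphic near the closure of $M_D$. Decomposing under the Galois group, we have $f=\sum_\alpha f_\alpha(t)\prod_s\zeta_s^{\alpha_s}$, where $0\leq\alpha_s<N$ and the $f_\alpha$ are holomorphic near $\overline D$.

Given $t\in D$, and for each $s$ a state $\ell_s$ over $b_s(t)$, we put
$$\Big(\bigotimes_s\ell_s\Big)(f)=\sum_\alpha f_\alpha(t)\prod_s\ell_s(\zeta^{\alpha_s}).$$

\begin{lemma}\label{lem-product}
The function $t'\mapsto\big(\bigotimes_s\ell_s^{\,b_s(t')}\big)(f)$ maps $D$ holomorphically into $\Pi$. In particular, $(\bigotimes_s\ell_s)(f)\in\Pi$.
\end{lemma}

\begin{proof}
The function is holomorphic near $\overline D$. By Lemma \ref{lem-transport}, its value at $t'\in\partial D$ is the integral of $f$ against a product probability measure on the fiber over $t'$. So its real part is positive on $\partial D$, and therefore on $D$.
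\end{proof}

This allows us to evaluate $f$ at points of the polydisc that do not lie on $M_D$. For $a\in\D^{S\cap D}$ and $t\in D$, define
$$f^\sharp(a,t)=\Big(\bigotimes_s\ev_{a_s}^{\,b_s(t)}\Big)(f).$$
If $(t,a)\in M_D$, then $f^\sharp(a,t)=f(t,a)$. By Lemma \ref{lem-product} and the Schwarz--Pick lemma,
\begin{equation}\label{eq-pick}
d\big(f^\sharp(a,t),f^\sharp(a,t')\big)\leq d_D(t,t').
\end{equation}
Let $p_s(\zeta)=b_s^{-1}(\zeta^N)$. We say that $a$ is \emph{$\eta$-near} $t$ if $d_D(p_s(a_s),t)\leq\eta$ for all $s$.

\begin{lemma}\label{lem-blocks}
Let $0<\eta\leq1/10$, and let $a,a^1,\dots,a^m$ be $\eta$-near $t$. Suppose that $d_\D(a_s,a_s^i)\leq\eta$ for all $s$ and $i$, and that the sets $\{s:a_s^i\neq a_s\}$ are pairwise disjoint. Then
$$\sum_{i=1}^m d\big(f^\sharp(a,t),f^\sharp(a^i,t)\big)^2\leq A\eta^2.$$
\end{lemma}

\begin{proof}
Put $\ell_s=\ev_{a_s}^{\,b_s(t)}$, and define $\ell_s^i$ in the same way from $a^i$. Let $\varphi\colon\D\to\Pi$ be holomorphic. The function $w\mapsto\ev_{a_s}^w(\varphi)$ maps $\D$ holomorphically into $\Pi$, and equals $\varphi(a_s)$ at $a_s^N$. Thus $d(\ell_s(\varphi),\varphi(a_s))\leq\eta$. The same holds for $a^i$, so $d(\ell_s(\varphi),\ell_s^i(\varphi))\leq3\eta$. It follows that
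$$|\ell_s^i(\varphi)-\ell_s(\varphi)|\leq\theta\re\ell_s(\varphi),\qquad\theta=e^{3\eta}-1<\tfrac12.$$
For each $s$, at most one $\ell_s^i$ differs from $\ell_s$. Hence, for all $v\in\D^m$, the functional $\ell_s+\theta^{-1}\sum_iv_i(\ell_s^i-\ell_s)$ is a state over $b_s(t)$. Applying the product of these states to $f$ gives, by Lemma \ref{lem-product}, a holomorphic map $\Phi\colon\D^m\to\Pi$. It satisfies $\Phi(0)=f^\sharp(a,t)$ and $\Phi(\theta e_i)=f^\sharp(a^i,t)$, where the $e_i$ are the coordinate vectors.

Compose $\Phi$ with an isomorphism $\Pi\to\D$ that sends $\Phi(0)$ to $0$, and call the result $\Psi=\sum c_\beta v^\beta$. Then $c_0=0$ and $\sum|c_\beta|^2\leq1$. By the Cauchy--Schwarz inequality,
$$\sum_i|\Psi(\theta e_i)|^2\leq\frac{\theta^2}{1-\theta^2}\sum_i\sum_{n\geq1}|c_{ne_i}|^2\leq\frac{\theta^2}{1-\theta^2}.$$
In particular $|\Psi(\theta e_i)|^2\leq 1/3$, so that $d_\D(0,\Psi(\theta e_i))\leq A|\Psi(\theta e_i)|$. The lemma follows.
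\end{proof}

A point of $M_D$ may lie very close to a branch point, and we need to push it away, one coordinate at a time. Let $z=(t,(\zeta_s))\in M_D$ with $t\notin S$, suppose that $D$ contains the ball of radius $1/2$ about $t$, and let $0<r<1/10$. We define $a(z,r)\in\D^{S\cap D}$ as follows. If $|t-s|\geq r$, put $a(z,r)_s=\zeta_s$. Otherwise, move $t$ directly away from $s$ until it is at distance $r$ from $s$, lift this path through $p_s$ starting at $\zeta_s$, and let $a(z,r)_s$ be the endpoint.

\begin{lemma}\label{lem-push}
Let $\delta$ be smaller than a suitable absolute constant, and let $0<r'\leq r\leq\delta$. Let $z'$ be obtained from $z$ by lifting a geodesic segment of length at most $\delta$ that misses $S$. Then $a(z,r)$ and $a(z',r')$ are $A\delta$-near $t$, and for all $s$
$$d_\D\big(a(z,r)_s,a(z',r')_s\big)\leq A\,\frac{1+\log(\delta/r')}{\log(1/\delta)}.$$
\end{lemma}

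\begin{proof}
The images under $p_s$ of both points lie within $2\delta$ of $t$, which gives the first assertion. If $|t-s|>\sqrt\delta$, then no pushing takes place, and the ball of radius $\sqrt\delta$ about $t$ lifts through $p_s$. By Schwarz--Pick, the distance is at most $A\sqrt\delta$.

Suppose that $|t-s|\leq\sqrt\delta$. Let $u$ be an isomorphism from the ball of radius $1/4$ about $s$ onto $\D$, with $u(s)=0$. Then $|u|$ is comparable to the distance from $s$, with absolute constants. The coordinate $-\log u$ identifies the universal cover of the punctured ball with $\Pi$, and the covering map lifts through $p_s$ to a holomorphic map $\Pi\to\D$. Our two points are the images of two points of $\Pi$ with real parts at least $\frac13\log(1/\delta)$. Their imaginary parts differ by at most $\pi$, and their real parts differ by at most $\log(1+\delta/r')+A$. Apply Schwarz--Pick once more.
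\end{proof}

Next we attach to each $t\in\HH\setminus S$ a short random path. Put $r_j=e^{-j^2}$, let $j_0$ be a large absolute constant, and set $\delta_0=r_{j_0}$. Choose $J\geq j_0$ so large that any two distinct points of $S$ within distance $1$ of $t$ are more than $8Jr_J$ apart.

\begin{defn}\label{defn-path}
Put $t_{j_0}=t$. Given $t_j$, with $j_0\leq j\leq J$, choose a geodesic segment of length $3jr_j$ that starts at $t_j$ and misses $S$. For $1\leq i\leq j$, let $t_j^i$ be its point at distance $3ir_j$ from $t_j$, and let
$$S_j^i=\{s\in S:|s-t_j^i|<r_j\}.$$
Move along the segment to $t_{j+1}=t_j^i$, where $i$ is chosen uniformly at random. At the last step $j=J$, choose only among those $i$ for which $S_J^i$ is empty. We call the result a \emph{random perturbation} of $t$.
\end{defn}

For each $j$ the sets $S_j^i$ are pairwise disjoint, and at most one of the $S_J^i$ is non-empty. The path has finitely many possible outcomes, each of length less than $1/10$. It depends neither on $D$ nor on $f$.

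\begin{prop}\label{prop-schwarz}
Let $t,t'\in\HH$ be joined by a geodesic segment of length at most $\delta_0$ that misses $S$, and suppose that $D$ contains the unit balls about $t$ and $t'$. Let $z,z'\in M_D$ be the endpoints of a lift of this segment. Lift random perturbations of $t$ and $t'$, starting at $z$ and $z'$, and let $Y$ and $Y'$ be their endpoints. Then
$$\EE\,d\big(f(Y),f(Y')\big)\leq1.$$
\end{prop}

\begin{proof}
Let $z_j$ and $z_j^i$ be the lifts of $t_j$ and $t_j^i$ along the path from $z$, and put $c_j=f^\sharp(a(z_j,r_j),t_j)$. The value $c_{j_0}$ is not random. The choice made at the last step ensures that $c_{J+1}=f(Y)$.

Condition on the path up to $z_j$, and put $a=a(z_j,r_j)$ and $\tilde a^i=a(z_j^i,r_{j+1})$. We apply Lemma \ref{lem-push} with $\delta=3jr_j$ and $r=r_j$. Taking $r'=r_{j+1}$ gives
$$d_\D(a_s,\tilde a_s^i)\leq A/j\qquad\text{for all } s.$$
If $s\notin S_j^i$, then $\tilde a_s^i=a(z_j^i,r_j)_s$, so taking $r'=r_j$ gives
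$$d_\D(a_s,\tilde a_s^i)\leq A(\log j)/j^2\qquad\text{for } s\notin S_j^i.$$
Let $a^i$ agree with $\tilde a^i$ on $S_j^i$, and with $a$ elsewhere. By Lemma \ref{lem-blocks} and Cauchy--Schwarz, the average over $i$ of $d(f^\sharp(a,t_j),f^\sharp(a^i,t_j))$ is at most $Aj^{-3/2}$. This remains true if one index is omitted. By Lemma \ref{lem-blocks} with $m=1$,
$$d\big(f^\sharp(a^i,t_j),f^\sharp(\tilde a^i,t_j)\big)\leq A(\log j)/j^2,$$
and by \eqref{eq-pick}, replacing $t_j$ with $t_j^i$ costs at most $Ajr_j$. Hence $\EE\,d(c_j,c_{j+1})\leq Aj^{-3/2}$. Summing over $j$, we get $\EE\,d(c_{j_0},f(Y))\leq Aj_0^{-1/2}$.

The same bound holds for $f(Y')$ and the value $c'_{j_0}$ attached to $z'$. Lemma \ref{lem-push} with $\delta=r=r'=\delta_0$, Lemma \ref{lem-blocks} with $m=1$, and \eqref{eq-pick} give $d(c_{j_0},c'_{j_0})\leq A/j_0^2$. We fix $j_0$ so large that all these applications of the lemmas are allowed, and that each of the three bounds is at most $1/3$.
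\end{proof}

\section{Planar covers of Fuchsian quotients}\label{sec-planar}

Let $\widehat X\to X$ be an unramified Galois cover of Riemann surfaces, possibly infinite, with group $\G$. Proposition \ref{prop-schwarz} suggests measuring the size of $g\in\G$ by
$$\|g\|=\inf_Y\ \sup_f\ \EE\,d\big(f(Y),f(gY')\big).$$
Here $Y$ runs over the random points of $\widehat X$ that take finitely many values, $Y'$ is an independent copy of $Y$, and $f$ runs over the holomorphic maps $\widehat X\to\Pi$. This section is devoted to the following result.

\begin{thm}\label{thm-planar}
For every $R\geq1$ there is a constant $\mu_1(R)$ with the following property. If $\mu(\Gamma)>\mu_1(R)$, then $X=X_\Gamma$ has an unramified Galois cover $\widehat X$, with torsion-free group $\G$, such that:
\begin{enumerate}
\item $\|g\|\geq R/16$ for every $g\neq1$ in $\G$;
\item there is a continuous map $q$ of degree $1$ from $X$ to a closed hyperbolic surface, such that the induced map on fundamental groups factors through $\G$.
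\end{enumerate}
\end{thm}

We will obtain $\widehat X$ by killing the short geodesics, as in Maskit's description of planar covers \cite{maskit}. To control it we extend Brooks's method of filling in cusps \cite{brooks} to holes filled by discs about which nothing is known. This rests on the next lemma.

\begin{lemma}\label{lem-koebe}
Fix $0\leq a<1$. Let $\varphi$ be a conformal embedding of $\{a<|w|<1\}$ in $\D$, with $|\varphi(w)|\to1$ as $|w|\to1$. Then the pullback by $\varphi$ of the hyperbolic metric is $(1+o(1))|dw|/(1-|w|)$ as $|w|\to1$, uniformly in $\varphi$.
\end{lemma}

\begin{proof}
By reflection, $\varphi$ extends to an injective meromorphic function on $\{a<|w|<1/a\}$. Given $w_0$ with $|w_0|=1$, compose $\varphi$ with a M\"obius map $\D\to\HH$ that sends $\varphi(-w_0)$ to $\infty$. The result $\psi$ is univalent on $\{|w-w_0|<(1-a)/2\}$, and real on the unit circle. For $w=(1-\delta)w_0$, Koebe's distortion theorem gives
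$$|\psi'(w)|=|\psi'(w_0)|(1+O_a(\delta)),\qquad\operatorname{Im}\psi(w)=\delta|\psi'(w_0)|(1+O_a(\delta)).\qedhere$$
\end{proof}

\subsection{Cores and collars}
Let $L$ be a constant to be chosen shortly. A \emph{short axis} is the axis of a hyperbolic element of $\Gamma$ of translation length at most $L$. A \emph{core} $Z$ is one of the following:
\begin{enumerate}
\item[(a)] a parabolic fixed point of $\Gamma$;
\item[(b)] an elliptic fixed point, of order $m\geq2$, that lies on no short axis;
\item[(c)] a short axis, along which the shortest translation in $\Gamma$ has length $\lambda\leq L$.
\end{enumerate}
Its stabilizer $\Gamma_Z$ is cyclic, except that in case (c) it may be dihedral. Let $\gamma_Z$ be, respectively, a generator of $\Gamma_Z$, the rotation by $2\pi/m$, or a translation by $\lambda$.

An \emph{end} of $Z$ is a component of $\Gamma_Z\backslash(\HH\setminus Z)$. There are two ends in the cyclic case of (c), and one otherwise. Each is an annulus $\{a<|w|<1\}$, with $Z$ at the inner boundary. Here $a=0$ in cases (a) and (b), and $a=e^{-\pi^2/\lambda}\leq e^{-\pi^2/L}$ in case (c). With $y=-\log|w|$, the metric $\omega_0$ induced from $\HH$ is $\sigma(y)|dw/w|$, where $\sigma(y)$ is respectively
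$$\frac1y,\qquad\frac1{m\sinh(y/m)},\qquad\frac{\lambda}{2\pi\sin(\lambda y/2\pi)}.$$
We call $2\pi\sigma(y)$ the \emph{girth}. It increases away from $Z$, and at a point of girth $W$ we have $y\leq\pi^2/W$. The element $\gamma_Z$ moves each point by at most its girth.

We \emph{cap} an end by adding the image of $Z$, which is a point or a segment, unless we are in the cyclic case of (c). In that case the cap is any closed disc attached along the inner boundary, with a compatible complex structure. A capped end is isomorphic to $\D$; let $\omega_1$ be its hyperbolic metric.

Let $\varepsilon>0$ be a small absolute constant. By Lemma \ref{lem-koebe} and the formulas for $\sigma$, we have
\begin{equation}\label{eq-close}
e^{-\varepsilon}\leq\omega_1/\omega_0\leq e^{\varepsilon}\quad\text{wherever the girth is at least } W_Z,
\end{equation}
whatever the cap. Here $W_Z=W_0\geq10$ is an absolute constant in cases (a) and (b), and $W_Z=W_1>L$ depends only on $L$ in case (c). We now set
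$$L=2W_0e^{2R+2},\qquad\mu_1(R)=W_1e^{2R+2},$$
and assume that $\mu(\Gamma)>\mu_1(R)$.

On each end, let $\tau$ be the signed distance from the circle of girth $W_Z$, increasing away from $Z$. For $\tau\geq0$, the logarithmic derivative of the girth with respect to $\tau$ lies in $[0,2]$; it is also the Laplacian of $\tau$. The \emph{collar} of $Z$ is the subset $\{\tau<R+1\}$ of $\HH$, with $Z$ included in cases (b) and (c). On it the girth is less than $W_Ze^{2R+2}$.

\begin{lemma}\label{lem-collars}
Distinct cores have disjoint collars. An elliptic point on a short axis $Z$ has its stabilizer contained in $\Gamma_Z$.
\end{lemma}

\begin{proof}
If $z$ lies in the collars of $Z$ and $Z'$, then $\gamma_Z$ and $\gamma_{Z'}$ move $z$ by less than $\mu(\Gamma)$, so they generate an elementary group. If neither is an involution, then $Z=Z'$. If only $\gamma_Z$ is an involution, then $Z'$ is a short axis through $Z$, contrary to (b). If both are involutions and $Z\neq Z'$, then each moves $z$ by less than $L/2$. Their product then has a short axis through $Z$, again contrary to (b). The last assertion holds because $\gamma_Z$ and the stabilizer of a point of $Z$ generate an elementary group.
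\end{proof}

Thus the quotients of the collars by the groups $\Gamma_Z$ embed disjointly in $X$. There are finitely many of them, since $\Gamma\backslash\HH$ has finite area. The short axes with cyclic stabilizer map to disjoint simple closed curves, which we call the \emph{cut curves}. Cutting $X$ along them gives finitely many compact \emph{pieces} $P$.

\subsection{The cover}
Let $\G$ be the quotient of $\pi_1(X)$ by the normal subgroup generated by the cut curves, and let $\widehat X$ be the corresponding cover. For a piece $P$, let $\overline P$ be the closed surface obtained by attaching a disc to each boundary circle. By van Kampen's theorem, $\G$ is the fundamental group of a graph of groups, with vertex groups $\pi_1(\overline P)$ and trivial edge groups. In particular, $\G$ is torsion-free.

The cut curves lift homeomorphically to $\widehat X$. They divide it into components $\widehat P$, each of which is the universal cover of some $\overline P$ with the lifted discs removed. The dual graph of this division is the Bass--Serre tree, and $\G$ acts freely on its edges. Since the $\widehat P$ are planar and are glued in a tree, $\widehat X$ is planar. By Theorem \ref{thm-koebe}, we may regard it as a domain in $\PP^1(\CC)$.

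Fix a component $\widehat P$ over a piece $P$. For each boundary circle $\beta$ of $P$, choose a lift $\widehat\beta\subset\partial\widehat P$. It is an analytic Jordan curve in $\PP^1(\CC)$, and the half $T_\beta$ of $\widehat X$ beyond it lies in one of the two closed discs that it bounds. We attach this disc to $P$ along $\beta$, using a neighborhood of $\widehat\beta$ as a chart. The result is a compact Riemann surface $X_P$, homeomorphic to $\overline P$, in which every end is capped.

The stabilizer of $\widehat P$ in $\G$ is $\pi_1(X_P)$. Each half of $\widehat X$ attached to $\widehat P$ is the translate of a unique $T_\beta$ by a unique element of this stabilizer. So the inclusions of $\widehat P$ and of the $T_\beta$ extend to a $\pi_1(X_P)$-equivariant holomorphic map
$$f_{\widehat P}\colon\widehat X\longrightarrow\widetilde X_P$$
to the universal cover of $X_P$. It sends distinct halves attached to $\widehat P$ into distinct lifted caps.

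\begin{lemma}\label{lem-metric}
The surface $X_P$ has genus at least $2$. In its hyperbolic metric, every non-contractible closed curve has length at least $R/2$, and distinct lifted caps in $\widetilde X_P$ are at distance at least $R/2$.
\end{lemma}

\begin{proof}
For each end in $P$, let $U$ be the union of its cap with $\{\tau\leq1\}$, and let $V$ be the union of its cap with $\{\tau<R+1\}$. The sets $V$ are disjoint discs in $X_P$. Fix a smooth function $\chi\colon\R\to[-2,2]$, equal to $2$ on $(-\infty,1/3]$ and to $-2$ on $[2/3,\infty)$. Define
$$\omega=\begin{cases}
e^{2\varepsilon}\omega_1&\text{on the caps, and where }\tau\leq0,\\
\max(e^{\varepsilon\chi(\tau)}\omega_1,\ \omega_0)&\text{where }0\leq\tau\leq1,\\
\omega_0&\text{outside the sets }U.
\end{cases}$$
By \eqref{eq-close}, the first term of the maximum is the larger near $\tau=0$, and the second is the larger near $\tau=1$. All cusps and elliptic points lie in the caps. The Laplacian of $\chi(\tau)$ is bounded by an absolute constant, so $e^{\varepsilon\chi(\tau)}\omega_1$ has curvature at most $-1/4$ if $\varepsilon$ is small enough. By Theorem \ref{thm-ahlfors}, the genus of $X_P$ is at least $2$, and its hyperbolic metric is at least $\omega/2$.

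A path from $U$ to the complement of $V$ has $\omega$-length at least $R$. This proves the assertion about caps. Now consider a closed curve of $\omega$-length less than $R$. If it meets some $U$, then it stays in the disc $V$ and is contractible. Otherwise it lies in $P$, and its $\omega_0$-length is less than $R\leq L$. Lift it to a path from $z$ to $\gamma z$ in $\HH$, with $\gamma\in\Gamma$. This path lies in a closed convex set $\widetilde P$, bounded by lifts of cut curves, which is stable under $\gamma$ and maps continuously onto $P$.

If $\gamma=1$, the curve is contractible by convexity. If not, then $\gamma$ is elliptic, or parabolic, or has a short axis. By convexity we may slide the path inside $\widetilde P$, along geodesics, towards the fixed point or the axis of $\gamma$. This deforms the curve into one of the discs $V$, so it is again contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-planar}]
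We identify each $\widetilde X_P$ with $\Pi$. Let $g\neq1$, and let $Y,Y',Y''$ be independent copies of a random point of $\widehat X$.

Suppose first that $g$ fixes a vertex $\widehat P$ of the tree, and put $f=f_{\widehat P}$. By equivariance and Lemma \ref{lem-metric},
\begin{align*}
R/2&\leq d(f(Y),f(gY))\\
&\leq d(f(Y),f(gY'))+d(f(gY'),f(Y''))+d(f(Y''),f(gY)).
\end{align*}
The three terms have the same expectation, which is therefore at least $R/6$.

Otherwise $g$ translates along a line $(\widehat P_i)_{i\in\Z}$ in the tree, say by $n\geq1$ steps. For $y\in\widehat X$, let $i(y)$ be the index of the vertex of this line that is nearest to the component containing $y$. (The circle between $\widehat P_i$ and $\widehat P_{i+1}$ is given the index $i$.) Then $i(gy)=i(y)+n$. Let $m\in\Z$ be a median of $i(Y)$, and put $f=f_{\widehat P_m}$. With probability at least $1/4$ we have $i(Y)\leq m\leq i(Y')$. In that case $g^{-1}Y$ and $gY'$ lie in different halves attached to $\widehat P_m$. By Lemma \ref{lem-metric},
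$$R/8\leq\EE\,d(f(g^{-1}Y),f(gY'))\leq\EE\,d(f(g^{-1}Y),f(Y''))+\EE\,d(f(Y''),f(gY')).$$
The two terms on the right are the expectations in the definition of $\|g\|$ for the functions $f\circ g^{-1}$ and $f$. This proves (1).

For (2), fix a piece $P$, and choose a closed topological disc in $X_P$ whose interior contains all the discs attached to $\partial P$. Let $q$ collapse to one point everything in $X$ except the part of $P$ outside this disc. The target is homeomorphic to $X_P$, the degree is $1$, and every cut curve is sent to a point.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

Let $X=X_\Gamma$, $\widehat X$, $\G$ and $R$ be as in Theorem \ref{thm-planar}. Let $B$ be a hyperbolic Riemann surface, let $\pi\colon C\to B$ be an abelian cover with discrete branch set $S$, and let $x\colon C\to X$ be holomorphic. We allow $C$ to be disconnected, and we fix a multiple $N\geq2$ of the exponent of the Galois group. A loop in $C$ determines, through $x$, a conjugacy class in $\G$, which we call its \emph{class}.

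Pull the cover back to the universal cover $\HH$ of $B$. We call a ball in $\HH$ \emph{good} if $x$ lifts to $\widehat X$ on each component of its preimage. We will show that goodness forces short commutators to have trivial class, and that this in turn forces goodness at twice the scale. The idea of trivializing short commutators goes back to the Zassenhaus--Margulis lemma.

\begin{prop}\label{prop-comm}
Let $0<\kappa\leq1$, and suppose that all balls of radius $\kappa$ are good. Let $\Phi\subset\pi_1(B\setminus S,t_0)$ be a subgroup generated by closed geodesic triangles of perimeter at most $T\kappa$. If $R>192(1+T/\delta_0)$, then every lift to $C$ of an element of $[\Phi,\Phi]$ is a loop with trivial class.
\end{prop}

\begin{proof}
The lifts are closed because the cover is abelian. The group $[\Phi,\Phi]$ is generated by conjugates of commutators of triangles, and a lift of such a conjugate is freely homotopic to a lift of the commutator itself. So it suffices to treat an arbitrary lift of the commutator of two triangles. Lift its image under $x$ to $\widehat X$, and let $g\in\G$ carry the initial point to the final point.

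Multiply the metric of $\HH$ by $3/\kappa$, so that the balls of radius $3$ are good, and write $S$ also for its preimage in $\HH$. The commutator lifts to a path in $\HH$ made of $12$ segments, of total length at most $12T$. Subdivide it at points $t_0,\dots,t_m$ into segments of length at most $\delta_0$, with $m\leq12+12T/\delta_0$. The point $t_m$ is the image of $t_0$ under a deck transformation of $\HH\to B$. Choose independent random perturbations of all the $t_i$, the one at $t_m$ being a copy of the one at $t_0$ transported by this deck transformation. Lift them to $C$, starting on our loop, and continue the lift of $x$ along them. This gives random points $Y_0,\dots,Y_m$ of $\widehat X$, and $Y_m=gY_0'$ for an independent copy $Y_0'$ of $Y_0$.

Let $f\colon\widehat X\to\Pi$ be holomorphic, and let $0\leq i<m$. Take a ball $D$ about $t_i$, of radius between $2$ and $3$, with no point of $S$ on its boundary. The surface $M_D$ covers the component of the preimage of $D$ that contains the $i$-th segment of our lifted path, and the same holds over a slightly larger ball. By goodness, $x$ lifts there to a map $\hat x$ that agrees with our continuation. Proposition \ref{prop-schwarz}, applied to $f\circ\hat x$, gives $\EE\,d(f(Y_i),f(Y_{i+1}))\leq1$.

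Summing over $i$, we obtain $\EE\,d(f(Y_0),f(gY_0'))\leq m$. The law of $Y_0$ does not depend on $f$, so $\|g\|\leq m<R/16$. Hence $g=1$.
\end{proof}

\begin{prop}\label{prop-double}
Suppose that $R>192(1+12/\delta_0)$. If there is a $\kappa>0$ such that all balls of radius $\kappa$ are good, then all balls of radius $1$ are good.
\end{prop}

\begin{proof}
We may assume that $B=\HH$. It is enough to pass from $\kappa\leq1$ to $2\kappa$. Let $V$ be a ball of radius $2\kappa$, and let $\Phi=\pi_1(V\setminus S,t_0)$, which is a subgroup of $\pi_1(\HH\setminus S,t_0)$. Every loop in $V\setminus S$ is homotopic to a polygon in general position. Joining its vertices to $t_0$ shows that $\Phi$ is generated by triangles of perimeter at most $12\kappa$.

Let $V'$ be a component of $\pi^{-1}(V)$, and let $\Phi'\subset\Phi$ be the fundamental group of $V'\setminus\pi^{-1}(S)$. By Proposition \ref{prop-comm}, the homomorphism $\Phi'\to\G$ kills $[\Phi,\Phi]$. It also kills the $N$-th power of a loop around a point of $S$, because the lift of this power is contractible in $V'$. These elements generate a subgroup of finite index in $\Phi$. So the image of $\Phi'$ in $\G$ is finite, and therefore trivial. Since $\Phi'$ surjects onto $\pi_1(V')$, the ball $V$ is good.
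\end{proof}

To obtain a bound that depends only on the genus of $B$, we use a standard topological fact.

\begin{lemma}\label{lem-degree}
Let $y\colon C\to\Sigma$ be a continuous map of closed oriented surfaces, with $\Sigma$ hyperbolic. Suppose that $C$ is cut by finitely many disjoint simple closed curves into parts whose fundamental groups have abelian image in $\pi_1(\Sigma)$. Then $\deg y=0$.
\end{lemma}

\begin{proof}
Thicken the curves to annuli. Abelian subgroups of $\pi_1(\Sigma)$ are cyclic, so after a homotopy each remaining part maps into a closed geodesic or a point. Consider one of the annuli. If its image is essential, lift it to the corresponding cyclic cover of $\Sigma$. Both boundary circles then lie on the closed geodesic of this cover, and we retract the annulus onto that geodesic. If its image is inessential, lift it to $\HH$. Each boundary circle then lies in a line or a point. Their union, with a connecting segment added if they are disjoint, is a tree, and we retract the annulus into this tree while fixing its boundary. Now $y(C)$ lies in finitely many geodesic arcs, so $y$ is not surjective.
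\end{proof}

\begin{prop}\label{prop-cong}
For every $r$, only finitely many conjugacy classes of congruence lattices satisfy $\mu(\Gamma)<r$.
\end{prop}

\begin{proof}
Let $\mu(\Gamma)<r$. By Theorem \ref{thm-fhr}, the degree $[F:\Q]$ is bounded. Choose $z$ such that the elements moving $z$ by at most $r$ generate a non-elementary group.

We claim that three of these elements already generate a non-elementary group $\Lambda$. Indeed, one of them, or a product of two, is an element $\gamma$ with $\gamma^2\neq1$. An elementary subgroup containing $\gamma$ preserves the fixed point or the axis of $\gamma$. The stabilizer in $\Gamma$ of this point or axis is elementary, so one of our elements lies outside it.

Lift the three generators to $\SL_2(\R)$. The traces of their products of length at most $3$ are bounded in terms of $r$. By Theorem \ref{thm-sa}(1), their squares are algebraic integers of bounded degree, all of whose conjugates are bounded. So these traces take finitely many values. They determine the irreducible triple up to conjugation by $\GL_2(\R)$. We may therefore assume that $\Lambda$ is fixed.

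By Theorem \ref{thm-sa}(2), the group $\Lambda$ determines $\mathcal B$. The preimage of $\Gamma$ meets $\mathcal B^1$ in a subgroup that is open, and hence closed, in the congruence topology. So it contains the closure of $\Lambda'$. Thus $\Gamma$ contains a lattice $\Gamma_\Lambda$ that depends only on $\Lambda$.

Finally, the covolume of a lattice is at least $\pi/21$, so $[\Gamma:\Gamma_\Lambda]$ is bounded. Hence $\Gamma$ normalizes one of the finitely many subgroups of $\Gamma_\Lambda$ of a bounded index. Each of these has finite index in its normalizer, which leaves finitely many possibilities for $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-geom}]
The second assertion follows from Proposition \ref{prop-cong}. For the first, let $\pi\colon C\to B$ be a connected abelian cover of a compact surface of genus $h$, and let $x\colon C\to X_\Gamma$ be holomorphic. If $h\leq1$, we pull back to a branched cover of $B$ of genus $2$. So we may assume that $h\geq2$. Take $R=A_0h$, with $A_0$ a large absolute constant, and put $\mu_0(h)=\mu_1(R)$.

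By compactness, the components of the preimages of small balls have uniformly small images in $X_\Gamma$. So all balls of some radius $\kappa>0$ are good, and by Proposition \ref{prop-double} all balls of radius $1$ are good.

The components of the thick part of $B$ have diameter at most $Ah$, since $B$ has area $4\pi(h-1)$. The thin part consists of annuli of bounded circumference, which we cut into annuli of bounded length. Thus $B$ is cut by disjoint simple closed curves, which we may take to miss $S$, into parts $W$ of diameter at most $Ah$.

Fix $W$ and $t_0\in W\setminus S$. Approximate a loop in $W\setminus S$ by a polygon with short sides in general position, and join its vertices to $t_0$ by geodesics of length at most $Ah$. This shows that the image of $\pi_1(W\setminus S)$ in $\pi_1(B\setminus S)$ lies in a group generated by triangles of perimeter at most $Ah$. We apply Proposition \ref{prop-comm} with $\kappa=1$. It shows that the fundamental group of each component of $\pi^{-1}(W)$ has abelian image in $\G$.

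Let $q$ be as in Theorem \ref{thm-planar}(2). By Lemma \ref{lem-degree}, we have $\deg x=\deg(q\circ x)=0$. Since $x$ is holomorphic, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $n\geq3$, and let $H\subset\SL_2(\Z/n\Z)$ be generated by $-1$ and the image of $\rho_{E,n}$. The modular curve $X(n)/H$ is defined over $\Q(\zeta_n)\subset\Kab$. Over $\CC$ it is $X_\Gamma$, for a congruence subgroup $\Gamma\subset\PSL_2(\Z)$ of index $[\SL_2(\Z/n\Z):H]$.

The curve $E$ gives a point of $X(n)/H$ over a finite abelian extension $K'$ of $K$. The curve defining $K$, the extension $K'$ and this point all descend to a finitely generated subfield of $k$. So we may assume that $\overline k\subset\CC$. Then $K'\CC$ is the function field of an abelian cover of a compact Riemann surface of genus $h$. The point is a map from this cover to $X_\Gamma$, and it is non-constant because $j(E)$ is. By Theorem \ref{thm-geom}, the group $\Gamma$ lies in one of finitely many conjugacy classes, depending only on $h$. Its covolume, and hence its index in $\PSL_2(\Z)$, is therefore bounded in terms of $h$. This holds for every $n$, and the image of $\rho_E$ is closed, so the theorem follows.
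\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The group $\SL_2(\widehat\Z)$ is topologically finitely generated, so it has finitely many open subgroups of index at most $c(h)$. Thus there is an $m=m(h)$ such that the image of $\rho_E$ contains the kernel of reduction modulo $m$. This gives (1) for $p>m$. The image contains
$$u=\begin{pmatrix}1&m\\0&1\end{pmatrix}\quad\text{and}\quad v=\begin{pmatrix}1&0\\m&1\end{pmatrix},\qquad\text{with}\qquad uv-vu=m^2\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
If $u$ and $v$ commute modulo $n$, or preserve a cyclic subgroup of order $n$ of $E[n]$, then $uv-vu$ kills a point of order $n$. Hence $n\mid m^2$, and we may take $n_0(h)=m^2$.
\end{proof}

\section{Points over abelian number fields}\label{sec-points}

Let $G$ be a finite abelian group, acting on $X^G$ by permuting the factors through the regular action. If $X$ is defined over a number field $F$, then a point of $X$ whose field of definition has Galois group $G$ over $F$ gives an $F$-point of $X^G/G$. Since Proposition \ref{prop-double} is local, it also controls entire curves on these varieties.

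\begin{thm}\label{thm-hyp}
For all but finitely many conjugacy classes of congruence lattices $\Gamma$, and for every finite abelian group $G$, each holomorphic map $\CC\to X_\Gamma^G/G$ is constant.
\end{thm}

\begin{proof}
Fix $R$ as in Proposition \ref{prop-double}. By Proposition \ref{prop-cong}, we may assume that $\mu(\Gamma)>\mu_1(R)$. Pull back $X_\Gamma^G$ along the given map, and normalize a component that dominates $\CC$. This gives a connected abelian cover $C\to\CC$, and it suffices to show that each coordinate $x\colon C\to X_\Gamma$ is constant.

Take $B=\{|t|<n\}$, with its hyperbolic metric. The cover and the map extend beyond $\overline B$, so all balls of some small radius are good. By Proposition \ref{prop-double}, so is the ball of radius $1$ about $0$. As $n\to\infty$ these balls exhaust $\CC$, so $x$ lifts to a map $\hat x\colon C\to\widehat X$. A bounded holomorphic function on a finite cover of $\CC$ is constant, so $f_{\widehat P}\circ\hat x$ is constant. Since $f_{\widehat P}$ is not constant, $\hat x$ is.
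\end{proof}

Lang \cite{lang} conjectured that a projective variety without non-constant entire curves has finitely many points over every number field. If so, Theorem \ref{thm-hyp} shows that, outside one finite list, a modular or Shimura curve over a number field $F$ has only finitely many points in the union of all abelian extensions of $F$ of degree at most $d$. This would hold for every $d$, and the exceptional list would depend neither on $d$ nor on $F$. Without the word ``abelian'' the statement is false as soon as $d$ reaches the gonality of the curve over $F$.

\end{document}
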